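\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\k{\mathbb{F}_2}
\def\o{\otimes}
\def\M{\mathcal{M}}
\def\Hu{\mathcal{H}}
\def\G{\mathcal{G}}
\def\grt{\mathfrak{grt}}
\def\ad{\mathrm{ad}}
\def\E{\overline{E}}
\def\bP{\overline{P}}
\def\bG{\overline{G}}

\begin{document}
\title{The second cohomology of the necklace Lie algebra\\ and the top cohomology of $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ribbon graphs which act on the necklace Lie algebra of every quiver
form a complex computing the cohomology of moduli spaces of curves. We
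determine its second cohomology: it consists of two classes which occur in
Schedler's quantization, together with the Grothendieck--Teichm\"uller Lie
algebra $\grt_1$. In particular, we prove that $H^{4g-6}(\M_g;\Q)$ is dual
to the degree $g$ part of $\grt_1$ for every $g\geq 2$. Thus the top weight
classes of Chan, Galatius, and Payne exhaust this group. The proof restricts
a class to trigonal curves, where it becomes a primitive element of a braided
Hopf algebra, and solves the resulting equation $2$-adically.
\end{abstract}

\section{Introduction}
\subsection{Background/Overview}
Ginzburg \cite{G} and Bocklandt and Le Bruyn \cite{BL} attach to a quiver
its necklace Lie algebra $L$, extending a construction of Kontsevich
\cite{K}. In \cite{S} Schedler makes $L$ a Lie bialgebra and quantizes it,
and in \cite{GS} this quantization is rewritten as a Moyal product. All of
these formulas are sums over ribbon graphs, independent of the quiver. It is
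natural to ask what other deformations of this universal kind exist. To first
order, this asks for the second cohomology of the ribbon graph complex. By
\cite{K}, its main part is the dual of $\bigoplus_g H^{4g-6}(\M_g;\Q)$, where
$\M_g$ is the moduli space of curves of genus $g$.

The degree $4g-6$ is the highest in which $\M_g$ can have rational
cohomology. Harer \cite{H} proves vanishing above $4g-5$, and vanishing in
degree $4g-5$ is proved in \cite{CFP} and \cite{MSS}; the latter paper does
this by computing the stable first homology of a necklace Lie algebra. Chan,
Galatius, and Payne \cite{CGP}, using Willwacher's theorem \cite{W}, identify
the top weight quotient of $H^{4g-6}(\M_g;\Q)$ with the dual of
$(\grt_1)_g$, the degree $g$ part of Drinfeld's Lie algebra \cite{D}. Some
other weights are studied in \cite{PW}. To our knowledge, the whole group has
been determined only in low genus (see \cite{Lo}, \cite{T}).

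In this paper, we prove that
\begin{equation}\label{main}
H^{4g-6}(\M_g;\Q)\cong (\grt_1)_g^{\,*}\qquad\text{for all } g\geq 2,
\end{equation}
and we deduce the full second cohomology of the ribbon graph complex
(Theorem \ref{mt} and Corollary \ref{nc}). Combined with the recent proof
\cite{OA} of the Deligne--Drinfeld conjecture, this gives the Betti number
$b_{4g-6}(\M_g)$ for every $g$. That result is not used in proving \eqref{main}.

We first stratify pointed curves with a function by the order of its pole, as
in Arbarello's flag \cite{Ar} and Bianchi's Hurwitz model of moduli space
\cite{Bi}. Following \cite{ETW} and \cite{KS}, we describe the strata by
braided Hopf algebras. A cohomology class then becomes a primitive element
$P$ of an algebra $E_3$, subject to one equation in an algebra $E_4$. Elements
of $\grt_1$ give solutions, and the work is to show that there are no others.
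For this we use representations of $E_4$ in characteristic two, coming from
the homomorphism $S_4\to S_3$. The idea of bounding the solutions of a
pentagon-like equation by reduction modulo $2$ is taken from \cite{OA}, although
the reduction used here is a different one.

Section \ref{es} introduces the algebras $E_d$ and relates them to curves.
Section \ref{ps} treats the solutions coming from infinitesimal braids, and
Section \ref{twos} solves the equation modulo $2$. Section \ref{ms} combines
these to prove the theorem. All cohomology has rational coefficients, and
$g\geq2$ unless stated otherwise.

\section{The necklace complex and the algebras $E_d$}\label{es}
\subsection{Definition of the necklace complex}
Let $L$ be the span of the cyclic paths in the double of a quiver $Q$. Put
$[e,e^*]=1=-[e^*,e]$ for $e\in Q$, and let all other pairs of arrows have
bracket zero. A ribbon graph with $k$ ordered vertices, directed edges, and
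$n$ boundary cycles defines a map $L^{\o k}\to S^nL$ as follows. Place a
necklace at each vertex, and assign distinct arrows of it to the half-edges
in all ways respecting the cyclic order. Multiply the brackets along the
edges, delete the chosen arrows, and read off the boundary cycles. The graph
with two vertices and one edge gives the Lie bracket of $L$.

After antisymmetrizing in the vertices, the connected graphs with all
valences at least three span Kontsevich's complex $\G$, graded by the number
of vertices. We regard it as a complex of universal cochains of $L$ with
values in $SL$ (cf.~\cite{MW}), so that $2$-cocycles are first order
deformations of the Poisson bracket on $SL$. By \cite{K},
\begin{equation}\label{kon}
H^k(\G)\cong\bigoplus_{g\geq0,\ n\geq 1,\ 2g-2+n>0}H_c^{2g-2+k}(\M_{g,n})^{S_n}.
\end{equation}
This is also the primitive part of the stable cohomology, relative to the
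symplectic Lie algebra, of the necklaces of length at least two for a quiver
with one vertex and many loops. We will only need \eqref{kon}, and only for
Corollary \ref{nc}.

\subsection{Definition of the algebras $E_d$}
Permutations are composed from right to left, and $|\sigma|$ is the least
number of transpositions with product $\sigma$. Let $E_d$ be the ring with a
generator $x_\tau=x_{ij}=x_{ji}$ of degree one for each transposition
$\tau=s_{ij}\in S_d$, and with relations
\begin{equation}
r_\sigma:=\sum_{\tau\tau'=\sigma}x_\tau x_{\tau'}=0\qquad(|\sigma|=2).
\end{equation}
Explicitly, $x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0$, and generators with
disjoint indices anticommute. Adding the relations $x_\tau^2=0$ would give the
variant \cite{MS} of the Fomin--Kirillov algebra \cite{FK}. The ring $E_d$ is
also graded by $S_d$; we call this degree the {\sl monodromy}. The group $S_d$
acts on $E_d$ by permuting indices.

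Let $A_d$ be the $\Q$-algebra with basis $S_d$ in which the product of $\sigma$
and $\sigma'$ is $\sigma\sigma'$ if $|\sigma\sigma'|=|\sigma|+|\sigma'|$, and zero otherwise. The
following is known, but the proof is short.

\begin{lemma}\label{kos}
The algebra $A_d$ is Koszul, with quadratic dual $E_d\o\Q$. The words
$x_{i_1j_1}\cdots x_{i_nj_n}$ with $i_l<j_l$ and $j_1\geq\cdots\geq j_n$
form a $\Z$-basis of $E_d$.
\end{lemma}
\begin{proof}
Every permutation is uniquely a product $s_{i_1j_1}\cdots s_{i_nj_n}$ with
$i_l<j_l$ and $j_1<\cdots<j_n$, and its length is then $n$. A product
$s_{ij}s_{i'j'}$ with $j\geq j'$ is zero in $A_d$, or equals a product of this
form with $j_1<j$. So $A_d$ is a quadratic algebra with a PBW basis. By
\cite{Pr} it is Koszul, and the stated words are a basis of its dual. Each
$r_\sigma$ expresses one word with $j_1<j_2$ through words with larger $j_1$, so
the stated words also span over $\Z$.
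\end{proof}

Thus the $y_i:=x_{id}$ generate a free algebra $F_{d-1}$, and
$E_d=F_{d-1}\o E_{d-1}$. For $i,j<d$ and $f\in F_{d-1}$ we have
$x_{ij}f=(-1)^{\deg f}s_{ij}(f)x_{ij}+\partial_{ij}f$, where
\begin{gather}
\partial_{ij}(ff')=(\partial_{ij}f)f'+(-1)^{\deg f}s_{ij}(f)\,\partial_{ij}f',\notag\\
\partial_{ij}y_j=-y_jy_i,\qquad \partial_{ij}y_k=0\quad(k\neq i,j),\qquad
\partial_{ij}(y_j^2)=y_iy_jy_i-y_jy_iy_j. \label{par}
\end{gather}
Set $t_{ij}=x_{ij}^2$. By \eqref{par}, $x_{ij}$ commutes with $t_{ik}+t_{jk}$,
as well as with $t_{kl}$, for distinct $i,j,k,l$. So the $t_{ij}$ satisfy the
infinitesimal braid relations (cf.~\cite{Ki}).

Make $E_d\o E_d$ a ring by
$(f\o h)(f'\o h')=(-1)^{\deg h\deg f'}f\sigma(f')\o hh'$, where $\sigma$ is the
monodromy of $h$. Then $\Delta x_\tau=x_\tau\o1+1\o x_\tau$ defines a ring
homomorphism $\Delta$. Indeed, the cross terms of $\Delta(x_\tau x_{\tau'})$ are
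$x_\tau\o x_{\tau'}-x_{\tau\tau'\tau}\o x_\tau$, so the $r_\sigma$ are primitive.
So are the $t_{ij}$.

\begin{ntn}
In $E_3$ put $a_1=x_{23}$, $a_2=x_{13}$, $a_3=x_{12}$, with indices taken
modulo $3$. Let $s_i$ be the monodromy of $a_i$, and let
$\rho=(123)=s_is_{i+1}$. Put $t_i=a_i^2$; the sum $t=t_1+t_2+t_3$ is central.
Let $F=F_2$ be the free algebra on $a_1,a_2$, so that $E_3/(t)=F\oplus Fa_3$.
We abbreviate words in the $a_i$, or in the $y_i$, by their indices: for
example $121$ means $a_1a_2a_1$. A {\sl square word} is a product of squares
of letters.
\end{ntn}

For $P\in E_3$, let $P_{ijk}\in E_4$ be its image under
$(1,2,3)\mapsto(i,j,k)$, and define
\begin{equation}\label{del}
\delta P=\sum_{i\in\Z/4}\bigl(x_{i,i+1}P_{i+1,i+2,i+3}-P_{i,i+1,i+2}\,x_{i+2,i+3}\bigr).
\end{equation}
Let $Z_g$ be the space of primitive, $\rho$-invariant elements $P\in E_3\o\Q$ of
degree $2g+2$ and monodromy $\rho$ such that $\delta P=0$. In the next subsection
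we will prove that
\begin{equation}\label{hz}
H_c^{2g}(\M_{g,1})\cong Z_g.
\end{equation}

We record three consequences of primitivity. Let $D_if$ be the coefficient of
$(\,\cdot\,)\o a_i$ in $\Delta f$, so that $D_ia_j=\delta_{ij}$ and
$D_i(ff')=fD_if'+(-1)^{\deg f'}(D_if)s_i(f')$. For $f\in F$, let $\mu(f)$ be the
coefficient of $\varepsilon$ when we put $a_1=1$ and $a_2=\varepsilon$, with $\varepsilon^2=0$.

\begin{lemma}\label{prim}
If $P\in Z_g$, then $P\in F$, $D_iP=0$, and $\mu(P)=0$.
\end{lemma}
\begin{proof}
Write $P=\sum f_la_3^l$ with $f_l\in F$, and let $l$ be maximal with $f_l\neq0$.
Setting $a_1=a_2=0$ in the second factor of $\Delta P$ leaves the term
$f_l\o a_3^l$. The result must be $P\o1$, so $l=0$. The second claim is clear.
A word of monodromy $\rho$ with just one letter $a_2$ has an odd number of letters
before it. Hence $-\mu(P)$ is the coefficient of $a_3\o a_1^{2g+1}$ in $\Delta P$.
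\end{proof}

\subsection{Proof of the isomorphism \eqref{hz}}
Let $\Hu_d$ be the orbifold of triples $(C,p,f)$, where $(C,p)\in\M_{g,1}$ and
$f$ is a holomorphic function on $C\setminus\{p\}$ with a pole of order exactly
$d$ at $p$. For large $N$, the functions with a pole of order at most $N$ form
a vector bundle of rank $N-g+1$ on $\M_{g,1}$, whose total space has $H_c^j=0$
for $j\leq 2g+3$. Removing the constants leaves
$\Hu=\Hu_2\cup\cdots\cup\Hu_N$, in which each $\Hu_2\cup\cdots\cup\Hu_d$ is
closed. Therefore
\begin{equation}\label{hh}
H_c^{2g}(\M_{g,1})\cong H_c^{2g+2}(\M_{g,1}\times\C)\cong H_c^{2g+3}(\Hu).
\end{equation}

We compute with Fox--Neuwirth cells, as in \cite{Bi}, \cite{ETW}, \cite{KS}. Group the
finite branch points of $f$ into {\sl columns} with equal real part, and order
them by real part and then by imaginary part. Their monodromies are
permutations $\sigma_1,\ldots,\sigma_m\neq1$ whose product is a $d$-cycle, and
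$\sum|\sigma_i|=n:=2g+d-1$ by the Riemann--Hurwitz formula. Fixing the division
into $k$ columns, and the $\sigma_i$ up to simultaneous conjugation, defines an
open cell of dimension $m+k$ (with a finite stabilizer acting trivially). We
orient it by the real parts of the columns and the imaginary parts of the
points. Cochains are conjugation invariant functions of these data. Taking
the product to be $c=(12\cdots d)$, we regard them as $c$-invariant functions.

Branch points can collide within $\Hu_d$ exactly when the preimage of a small
disk containing them is a union of disks. By Riemann--Hurwitz, this means that
the lengths of their monodromies add. So a cell has two kinds of faces of
codimension one in $\Hu_d$:

(1) Two adjacent points of a column collide. This gives the bar differential
of $A_d$ in that column.

(2) Two adjacent columns are shuffled together, with the sign of the shuffle.
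We take the base point on the right. Then the monodromies of the right column
are unchanged, and each monodromy of the left column is conjugated by those of
the right column which come to precede it.

Take cohomology first with respect to (1). By Lemma \ref{kos}, only cells in
which every $\sigma_i$ is a transposition contribute, and each column contributes
a copy of the positive degree part of $E_d\o\Q$. The terms with $k$ columns lie
in degree $n+k$, and (2) induces, up to sign, the reduced coproduct from $k=1$ to
$k=2$. It follows that
\begin{equation}\label{hd}
H_c^j(\Hu_d)=0\quad(j<2g+d),\qquad H_c^{2g+d}(\Hu_d)=\mathrm{Prim}_d,
\end{equation}
where $\mathrm{Prim}_d$ is the space of $c$-invariant primitive elements of
$E_d\o\Q$ of degree $n$ and monodromy $c$. The element attached to a cocycle is
read off from its values on the one-column cells $(\tau_1,\ldots,\tau_n)$.

The space $\Hu_2$ has the rational cohomology of a braid group, which lies in
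degrees $0$ and $1$ \cite{Arn}. So $H_c^j(\Hu_2)=0$ for $j\leq4g$, and in
particular for $j\leq2g+4$. By \eqref{hd} the same holds for $\Hu_d$ when
$d\geq5$. Hence \eqref{hh} is the kernel of the connecting map
$\mathrm{Prim}_3\to\mathrm{Prim}_4$ of $\Hu_3\cup\Hu_4$. It remains to identify this map with
$\pm\delta$.

Suppose that a sequence $f_\nu\in\Hu_4$ converges to $f\in\Hu_3$. The convergence is
uniform on compact subsets of $C\setminus\{p\}$. So over any large disk,
$f_\nu$ eventually splits into a triple cover close to $f$ and one unramified
sheet. Exactly one simple branch point is left over, and it tends to $\infty$.
Conversely, suppose that the $f_\nu$ split in this way, with the triple covers
tending to $f$. The complement of the triple cover is then a disk containing the
marked point, surrounded by an annulus of arbitrarily large modulus. So the pointed
curves converge to $(C,p)$, and $f_\nu\to f$.

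Thus the boundary of a cell of $\Hu_4$ meets $\Hu_3$ only in cells of lower
dimension. For a one-column cell $(\tau_0,\ldots,\tau_{2g+2})$, a face of
codimension one in $\Hu_3$ arises by sending the first or last point to $\infty$.
It exists exactly when the remaining transpositions fix a common sheet. These
are the two outer faces of a simplex of odd dimension $2g+3$, so they have
opposite signs. This is formula \eqref{del}, and \eqref{hz} is proved.

\section{The elements of $E_3$ associated to infinitesimal braids}\label{ps}
\subsection{Definition of the elements $P(\alpha)$}
In this section the coefficient ring is $\Z$ or $\Z/2^k$. Let $U_d$ be the
enveloping algebra of the infinitesimal braid Lie algebra. It has primitive
generators $t_{ij}=t_{ji}$ of weight one and relations
$[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$. As a module it is the tensor product
of the free algebra on the $t_{id}$ with $U_{d-1}$. It maps to $E_d$, and
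$U_3$ is thereby identified with the span of the square words of $F$ times
powers of $t$. The $i$-th {\sl forgetful map} sends all $t_{ij}$ to zero. For
$\psi\in U_3$ and disjoint sets $I_1,I_2,I_3$, we write $\psi^{I_1,I_2,I_3}$ for
the result of replacing $t_{ab}$ by $\sum_{i\in I_a,j\in I_b}t_{ij}$. Put
\begin{equation}
\Pi=\psi^{1,2,3}+\psi^{1,23,4}+\psi^{2,3,4}-\psi^{12,3,4}-\psi^{1,2,34}\in U_4,
\end{equation}
and let $\Pi^{ijkl}$ be its image under $(1,2,3,4)\mapsto(i,j,k,l)$. The space
$(\grt_1)_g$ consists of the rational Lie polynomials $\psi(t_{12},t_{23})$ of weight
$g$ satisfying
\begin{equation}\label{grt}
\psi^{3,2,1}=-\psi,\qquad \psi+\psi^{2,3,1}+\psi^{3,1,2}=0,\qquad \Pi=0.
\end{equation}

Call $\alpha\in U_3$ {\sl symmetric} if it has weight $g$ and $s_3\alpha=\alpha$.
Since $s_3$ permutes a basis of $U_3$, symmetric elements lift from $\Z/2^k$
to $\Z$, and from $U_3/(t)$ to $U_3$. Put $\alpha_i=\rho^i\alpha$ and
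$\psi=\alpha_3-\alpha_1=\alpha^{1,2,3}-\alpha^{2,3,1}$. The first two equations of
\eqref{grt} hold, and expanding in terms of $\alpha$ gives the usual identities for
a Harrison coboundary,
\begin{equation}\label{har}
\Pi^{4321}=-\Pi,\qquad \Pi^{1234}-\Pi^{2134}+\Pi^{2314}=\Pi^{2341}.
\end{equation}

We define $P(\alpha)$ to be the value on the relation $r_\rho=\sum a_ia_{i+1}$
of the derivation $a_i\mapsto u_i:=[a_i,\alpha_i]$, from the free algebra to $E_3$:
\begin{equation}\label{pa}
P(\alpha)=\sum_i\bigl(a_{i-1}u_i+u_{i+1}a_{i-1}\bigr).
\end{equation}
It is $\rho$-invariant, of degree $2g+2$ and monodromy $\rho$. The $D_j$ kill $U_3$;
since $s_i\alpha_i=\alpha_i$ and $s_{i-1}u_i=u_{i+1}$, they kill $u_i$ and $P(\alpha)$.

More generally, for $\Phi\in U_d$ and $i,j<d$, let $B_{ij}(\Phi)$ be the value on
$r_{(ijd)}=x_{ij}y_j+y_jy_i+y_ix_{ij}$ of the derivation $x_{ij}\mapsto0$,
$y_j\mapsto[\Phi,y_j]$, $y_i\mapsto[s_{ij}\Phi,y_i]$. If $\Phi$ is a combination of
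square words, then \eqref{par} gives
\begin{equation}\label{five}
B_{ij}(\Phi)=\phi\,y_jy_i-y_j\phi\,y_i+y_jy_i\,\phi+(\partial_{ij}\Phi)y_j+y_i\,\partial_{ij}\Phi,
\qquad \phi=\Phi-s_{ij}\Phi.
\end{equation}
Inner derivations vanish on relations, so we may subtract $\alpha_3$ from each
$\alpha_i$. This shows that $P(\alpha)=B_{12}(\psi)$. Treating $t$ as a scalar and
writing $\partial=\partial_{12}$, we get
\begin{equation}\label{pf}
P(\alpha)=\phi\,a_1a_2-a_1\phi\,a_2+a_1a_2\,\phi+(\partial\psi)a_1+a_2\,\partial\psi,
\qquad \phi=\psi-s_3\psi=\alpha_2-\alpha_1.
\end{equation}
In particular, $P(\alpha)$ lies in $F$ modulo $t$. There it is killed by $\mu$: for
$a_1=1$, $a_2=\varepsilon$ we have $\partial t_2=-\partial t_1=\varepsilon$, so
$\partial\psi=-\varepsilon(\psi-s_3\psi)$, and the terms of \eqref{pf} cancel.

\subsection{The formula for $\delta P(\alpha)$}
\begin{lemma}\label{dpa}
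Let $\alpha$ be symmetric. For $\{i,j,k\}=\{1,2,3\}$ put $B_{ij}=B_{ij}(\Pi^{kij4})\in E_4$. Then
\begin{equation}\label{dp}
\delta P(\alpha)=x_{12}B_{23}+x_{23}B_{13}+y_3B_{12}-B_{23}y_1-B_{13}x_{12}-B_{12}x_{23}.
\end{equation}
\end{lemma}
\begin{proof}
Write $P=P(\alpha)$. Define a derivation $\xi$ from the free algebra on the $x_\tau$ to $E_4$ by
\[
\xi(x_{ij})=[x_{ij},\alpha^{i,j,k}],\qquad \xi(y_k)=[y_k,\alpha^{i,j,k}-\psi^{ij,k,4}].
\]
Then $\xi(r_{(123)})=P_{123}$. Also $\xi(x_{ij}y_k+y_kx_{ij})=0$, because $x_{ij}$
commutes with $\psi^{ij,k,4}$. Put
$\gamma=\alpha^{i,j,k}-\psi^{k,ij,4}-\alpha^{i,j,4}$, which is symmetric in $i,j$. Then
\[
\alpha^{k,i,j}-\psi^{ki,j,4}=\gamma+\alpha^{j,4,i}+\Pi^{kij4}+\psi^{k,i,j4}.
\]
As $\psi^{k,ij,4}$ commutes with $x_{ij}$ and $\psi^{k,i,j4}$ with $y_j$, we get
\[
\xi(x_{ij})=[x_{ij},\gamma+\alpha^{i,j,4}],\qquad
\xi(y_j)=[y_j,\gamma+\alpha^{j,4,i}+\Pi^{kij4}],
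\]
and likewise for $y_i$. Hence $\xi(r_{(ij4)})=P_{ij4}-B_{ij}$. Finally, for
$c=(1234)$ we have $\sum_\tau x_\tau r_{\tau c}=\sum_\tau r_{c\tau}x_\tau$ in the
free algebra, since both sides are the sum of all words of length three and
monodromy $c$. Applying $\xi$ gives \eqref{dp}.
\end{proof}

\subsection{The primitivity condition}
For $P\in F$, let $\phi_P$ be the combination of square words $w$, containing both
letters, in which $w$ has the same coefficient as $w\,a_1a_2$ has in $P$.

\begin{lemma}\label{lie}
Work over $\Z/2^k$. Let $P\in F$ be primitive, and suppose that $P\equiv P(\alpha)\pmod t$
with $\alpha$ symmetric. Then $\alpha$ can be chosen so that $P=P(\alpha)$, $\phi=\phi_P$,
and $\alpha$ is primitive and killed by the forgetful maps.
\end{lemma}
\begin{proof}
Reduce $\phi$ and $\psi$ modulo $t$ to polynomials in $t_1,t_2$. Then $P$ equals the
right side of \eqref{pf}, since $F$ embeds in $E_3/(t)$. Adding $t_3^g$ to
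$\alpha$ does not change $P(\alpha)$, and adds $t_2^g-t_1^g$ to $\phi$. As
$s_3\phi=-\phi$, we may assume that $\phi$ contains neither $t_1^g$ nor $t_2^g$.

Let $w$ be a nonempty square word. Then $w\,a_1a_2$ can occur in the second term of
\eqref{pf} only if $w$ is a power of $t_1$, and in the fifth only if $w$ is a
power of $t_2$. It cannot occur in the third or fourth. So $\phi=\phi_P$.

Write $\Delta\phi=\sum_w\phi_w\o w$. Since $\partial\psi=a_3\psi-s_3(\psi)a_3$, each term
of \eqref{pf} is built from elements of $U_3$ and two further letters. In the
part of $\Delta P$ whose first factor has trivial monodromy, both of these letters
go to the second factor. Take the coefficient of $(\,\cdot\,)\o w\,a_1a_2$ in this
part, where $w$ has weight $b$ with $0<b<g$. By the previous paragraph,
$\phi_w=0$ if $w$ contains both letters, and $\phi_w=s_1\phi_w$ if $w=t_1^b$. In
the latter case, cocommutativity of $U_3$ shows that $\phi_w$ is a multiple of
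$t_2^{g-b}$. Since $s_1t_2=t_3$, it is zero. The case $w=t_2^b$ follows by applying $s_3$.

So $\phi$ is primitive. Its abelianization vanishes, since the coefficient of
$t_1^at_2^b$ there is that of $t_1^a\o t_2^b$ in $\Delta\phi$. It is therefore
unchanged when central elements are added to its arguments, and so $\rho\phi$
and $\rho^2\phi$ are again polynomials in $t_1,t_2$. The relations
$\phi+\rho\phi+\rho^2\phi=0$ and $\psi=-\rho^2\phi$ hold modulo $t$, and hence hold in $U_3$.
Now replace $\alpha$ by $(\rho\phi-\rho^2\phi)/3$.
\end{proof}

\subsection{The pentagon condition}
\begin{lemma}\label{pent}
Work over $\Z/2^k$. Let $\alpha$ be symmetric, primitive, and killed by the forgetful
maps. If $\delta P(\alpha)=0$, then $\Pi=0$.
\end{lemma}
\begin{proof}
The element $\Pi$ and its permutations are primitive and killed by all four
forgetful maps. Using the fourth map as in Lemma \ref{prim}, we see that they are
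combinations of square words in $y_1,y_2,y_3$. By the other three, each of these
words contains all three letters. So \eqref{five} applies, and the component of
\eqref{dp} in $F_3\o1$ reads
\begin{equation}\label{dpf}
\partial_{12}B_{23}+\partial_{23}B_{13}+y_3B_{12}-B_{23}y_1=0.
\end{equation}
Call a word {\sl good} if it has the form $w\,232\,w'\,31$, where $w,w'$ are square
words and $ww'$ contains the letter $1$. We collect the good words in \eqref{dpf}.

No word of $B_{23}$ ends in $31$, so neither does any word of $\partial_{12}B_{23}$.
A word of $y_3B_{12}$ ending in $31$ begins with $32$, so it is not good. A good
word of $\partial_{23}B_{13}$ must come from a word of $B_{13}$ ending in an
isolated $1$. Such words occur in $\phi\,31-3\,\phi\,1$, where
$\phi=\Pi^{2134}-\Pi^{2314}$, and otherwise have the form $1\,w\,131$ with $w$ a square
word containing $2$. The latter begin with an odd number of $1$'s. This property is
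preserved by $\partial_{23}$ and is not shared by good words.

We are left with $\bigl(\partial_{23}(\phi\,y_3-y_3\phi)-B_{23}\bigr)y_1$. It is the
sum of $\partial_{23}(\phi-\Pi^{1234})\,31$, of words ending in $21$ or beginning with
$32$, and of words $2\,w\,232\,w'\,1$ and $2\,w\,323\,w'\,1$ with $w,w'$ square words. These last
words are not good either. To see this, take the initial segment preceding a maximal
run of two or more $1$'s, and cancel adjacent equal letters. For these words we get $2$,
$32$, or $2323$, whereas for a good word we get $232$ or the empty word.

By \eqref{har}, $\phi-\Pi^{1234}=-\Pi^{2341}$. The coefficients of the words
$w\,232\,w'$ determine $\partial_{23}\Pi^{2341}$, so this element is zero. By
induction on the weight, looking at the last square, a combination of square
words killed by $\partial_{23}$ is a polynomial in $y_1^2$ and $y_2^2+y_3^2$. Since
$\Pi^{2341}$ vanishes when $y_2=0$, it is zero.
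\end{proof}

\section{The equation $\delta P=0$ modulo $2$}\label{twos}
In this section all coefficients are in $\k$, and $\E=E_3/(t)$. Let $J\subset E_4$
be the ideal generated by the $t_{ij}-t_{kl}$ with $\{i,j,k,l\}=\{1,2,3,4\}$. We
will prove the following.

\begin{prop}\label{two}
Let $P\in E_3$ be $\rho$-invariant, of degree $2g+2$ and monodromy $\rho$. Suppose that
its image in $\E$ lies in $F$ and is killed by the $D_i$ and by $\mu$. If
$\delta P\in J$, then $P\equiv P(\alpha)\pmod t$ for some symmetric $\alpha$.
\end{prop}

We will write $P$ as a polynomial in seven free letters. Two representations of
$E_4/J$ will then show that few words can occur.

\subsection{Definition of the subalgebra $K$}
For $f\in\E$ put $\ad_if=a_if+s_i(f)a_i$. Direct expansion gives
\begin{equation}\label{ad}
\ad_i(ff')=(\ad_if)f'+s_i(f)\,\ad_if',\qquad \ad_i^2=[t_i,\,\cdot\,],\qquad
\sum_i\ad_i\,\ad_{i\pm1}=0.
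\end{equation}
We have $\ad_it_i=0$. Put $c_i=\ad_it_j$ for $j\neq i$, and
$q^\pm=\ad_ic_{i\pm1}$. Applying the last identity of \eqref{ad} to the $t_j$ shows that
$q^\pm$ does not depend on $i$. Explicitly,
\begin{gather}
t_1=11,\quad t_2=22,\quad c_1=122+111+221,\quad c_2=211+222+112,\quad c_3=121+212,\notag\\
q^+=2121+1112+1222,\qquad q^-=1212+2221+2111. \label{seven}
\end{gather}
Let $K\subset F$ be the subalgebra generated by these seven elements, which we now call
{\sl letters}. The monodromy of $c_i$ is $s_i$, and that of $q^\pm$ is $\rho^{\pm1}$. We
denote positive degree parts by $K^+$ and $\E^+$.

\begin{lemma}\label{kl}
The algebra $K$ is free on the seven letters. It is stable under $S_3$ and the
$\ad_i$, and $\Delta K\subset\E\o K$. As a left $K$-module, $\E$ is free with basis
\[
\Lambda=\{1,\ a_1,\ a_2,\ a_1a_2,\ a_2a_1,\ a_1a_2a_1\}\cdot\{1,\ a_3\}.
\]
An element of $F$ lies in $K$ if and only if it is killed by the $D_i$.
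\end{lemma}
\begin{proof}
Modulo the right ideal of $F$ generated by \eqref{seven}, we have $212\equiv121$, and
the words $11$, $22$, $122$, $211$, $1211$, $1212$ vanish. So $F$ is spanned by the
words in the seven letters times the first six elements of $\Lambda$. These products are
a basis because $(1-2x)(1+2x+2x^2+x^3)=1-2x^2-3x^3-2x^4$. This proves both
freeness claims, and stability follows from \eqref{ad}.

If $\Delta f=\sum f'\o f''$ and $f''$ has monodromy $\sigma$, then
\[
\Delta\,\ad_if=\sum\bigl(a_if'\o f''+s_i(f')\,(s_i\sigma s_i)(a_i)\o s_if''+s_if'\o\ad_if''\bigr).
\]
Starting from the primitive $t_j$, this gives $\Delta K\subset\E\o K$. As $K$ is zero in
degree one, the $D_i$ kill $K$ and are left $K$-linear. Finally, $D_2$ sends
$a_2,a_1a_2,a_2a_1,a_1a_2a_1$ to the distinct elements $1,a_1,a_3,a_1a_3$ of
$\Lambda$, while $D_2a_1=0$ and $D_1a_1=1$. This proves the last claim.
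\end{proof}

\begin{ntn}
Let $T\subset K$ be the subalgebra generated by $t_1,t_2$, and $K_i$ the one generated by
$T$ and $c_i$. For $f\in K^+$ write $f=\sum_uf^uu$, where $u$ runs over the seven letters. From now
on, $P\in K$ denotes the image of the element in Proposition \ref{two}. We put
$\bP=s_iP$, which is independent of $i$, and $G=\ad_1P$, $\bG=\ad_3\bP=s_2G$.
\end{ntn}

\subsection{Representations of $E_4$}\label{reps}
The homomorphism $S_4\to S_3$, which underlies the trigonal construction
\cite{R}, suggests sending both $x_{ij}$ and $x_{k4}$ to $a_k$. This sends
$x_{ij}x_{k4}+x_{k4}x_{ij}$ to $2t_k$, which is why we work in characteristic two. We
will use small deformations of this map.

Let $V$ be an $\E$-module with linear operators $\theta_1,\theta_2,\theta_3$ of sum zero, such that
\begin{equation}\label{th}
[\theta_i,a_i]=[\theta_i,t_j]=0,\qquad\theta_i\theta_j=\theta_ia_l\theta_j=0\qquad\text{for all }i,j,l.
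\end{equation}
The operators $v_i=1+\theta_i$ are the nontrivial elements of an action of the Klein
four-group. For $\{i,j,k\}=\{1,2,3\}$, let $x_{ij}$ act by $a_k$, and let $x_{i4}$
act by $v_ja_iv_j=a_i+[\theta_j,a_i]$, which is independent of $j\neq i$. The relations
on the indices $i,j,4$ are the $v_k$-conjugates of those on $1,2,3$. Also
$[a_i,[\theta_j,a_i]]=[t_i,\theta_j]=0$, and $x_{i4}^2$ acts by $t_i$. So $V$ is a module
over $E_4/J$, and
\begin{equation}\label{act}
P_{123},\ P_{234},\ P_{341},\ P_{412}\quad\text{act by}\quad
P,\ v_1\bP v_1,\ v_2Pv_2,\ v_3\bP v_3.
\end{equation}

To construct such $V$, we use the graded $\E$-module
\[
Y=\langle z_1,z_2,z_3\rangle/(z_1+z_2+z_3)\ \oplus\ \langle e_1,e_2,e_3\rangle\ \oplus\
\langle f^+,f^-\rangle\ \oplus\ \E^+m.
\]
Here $z_i,e_i,f^\pm,m$ have degrees $0,1,2,2$, the last summand is a copy of $\E^+$, and
\[
a_iz_i=0,\qquad a_iz_{i\pm1}=e_i,\qquad a_ie_i=0,\qquad a_ie_{i\pm1}=f^\pm,\qquad
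a_if^\pm=a_{i\pm1}m.
\]
The relations of $\E$ are $\sum_ia_ia_{i+l}$ for $l\in\Z/3$. Each gives two equal terms
on $z_j$ and on $e_j$, and on $f^\pm$ it gives another relation times $m$. So $Y$ is a
module. The group $S_3$ acts compatibly: it permutes indices and fixes $m$, and
transpositions exchange $f^+$ and $f^-$. We have $t_iz_j=0$ and $K^+Y\subset\E^+m$.

For any $\E$-module $M$, the coproduct makes $Y\o M$ a module, with
$a_i(y\o v)=a_iy\o v+s_iy\o a_iv$. The map $v\mapsto z_i\o v$ commutes with $a_i$ and
with all $t_j$. Using it as $\theta_i$ from each summand to the next, we obtain two
modules satisfying \eqref{th}:
\begin{equation}
V_1=\E\oplus(Y\o\E),\qquad V_2=\k\oplus Y\oplus\bigl((Y\o Y)/\E\cdot(Y\o Y)_{\leq1}\bigr).
\end{equation}
Our hypothesis implies that $\delta P$ acts on both by zero.

\subsection{The words which occur in $P$}
\begin{lemma}\label{pass}
The $K$-module $Y\o K$ is free on $Y\o1$. Let $j\leq4$, and let $W\in K$ be homogeneous with
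$z_l\o W\in K\cdot(Y_{\leq j}\o1)$. Then every word of $W$ is a word of $K_l$, possibly followed
by one further letter of degree at most $j$.
\end{lemma}
\begin{proof}
If $w\in K$ has monodromy $\sigma$, then $w(y\o1)=\sigma y\o w$ plus terms whose second
factor has lower degree. So $w\o y\mapsto w(y\o1)$ is an isomorphism $K\o Y\to Y\o K$.

The formula $y*a_i=a_is_iy$ defines a right action of $\E$ on $Y$, and on $\E m$. The
map $y\o w\mapsto y*w$ kills $\E^+\cdot(Y\o\E)$. Hence $y*w$ is the coefficient of $1$
in the element of $K\o Y$ corresponding to $y\o w$. By symmetry we may take $l=1$. Then
$z_1*a_1=z_1*a_2^2=0$ and $z_1*a_2a_1=f^-$, so \eqref{seven} gives
\[
z_1*c_2=m*a_2,\quad z_1*c_3=m*a_3,\quad z_1*q^+=m*a_3a_1,\quad z_1*q^-=m*a_2a_1.
\]
The map $f\mapsto m*f$ from $\E$ to $\E m$ is onto, hence bijective. The elements
$a_2,a_3,a_3a_1,a_2a_1$ are independent over $K$ on the left, by Lemma \ref{kl}. They are
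also independent on the right, since $a_iw=s_i(w)a_i+\ad_iw$. Thus $z_1*W'\neq0$ for
every nonzero combination $W'$ of words beginning with $c_2,c_3,q^+$, or $q^-$.

Now write $W=\sum_\beta\beta W_\beta$, where $\beta$ runs over the words of $K_1$, and each
$W_\beta$ is a scalar or a combination of the kind just described. Then
$z_1\o W=\sum\beta(z_1\o W_\beta)$. The terms with $\deg W_\beta\leq j$ lie in
$K\cdot(Y_{\leq j}\o1)$, so we may discard them. If any term remains, take one with
$\beta$ of least degree. The coefficient of $\beta$ in $K\o Y$ is then $z_1*W_\beta$. This is
nonzero and has degree greater than $j$, a contradiction.
\end{proof}

\begin{lemma}\label{words}
We have
\begin{gather}
G+\bG\in K_2,\label{wa}\\
P^{c_i}\in K_{i-1},\qquad P^{q^+}\in T,\qquad P^{q^-}=0.\label{wb}
\end{gather}
\end{lemma}
\begin{proof}
On $V_1$, any product containing two $\theta$'s vanishes. By \eqref{act}, the terms of
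\eqref{del} containing $P_{123}$ and $P_{341}$ add up to $[\theta_2,a_1P+Pa_3]$. Using
$\theta_1+\theta_3=\theta_2$, the others add up to $[\theta_2,a_3\bP+\bP a_1]$. So
$[\theta_2,G+\bG]=0$, which gives $z_2\o(G+\bG)=(G+\bG)(z_2\o1)$. Now \eqref{wa} follows
from Lemma \ref{pass} with $j=0$.

Next apply $\delta P$ to $1\in\k\subset V_2$. The four terms which contribute to the last summand are
\begin{align*}
x_{23}P_{341}&:\ a_1(z_2\o Pz_2), & x_{12}P_{234}&:\ a_3(z_1\o\bP z_1),\\
P_{234}x_{41}&:\ z_1\o\bP e_1, & x_{34}P_{412}&:\ e_3\o\bP z_3.
\end{align*}
Since $a_1P=G+\bP a_1$ and $a_3\bP=\bG+Pa_3$, their sum is
\begin{equation}\label{X}
X=z_2\o(\bP e_1+Pe_3)+e_1\o Pz_2+e_3\o\bP z_2+z_3\o Gz_2+z_2\o\bG z_1.
\end{equation}
So $X$ lies in $Y\o\E^+m$, and also in $\E\cdot(Y\o Y)_{\leq1}\subset K\cdot(Y\o Y)_{\leq8}$.
We claim that
\begin{equation}\label{low}
X\in K\cdot(Y\o\E^+m)_{\leq8}.
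\end{equation}
The $K$-module $\E^+$ is free, with basis $\Lambda\setminus\{1\}$ together with the seven
letters. All of these have degree at most $4$. The quotient $Y/\E^+m$ is killed by $K^+$ and
lies in degrees at most $2$. So the $K$-module $Y$ has generators and relations in
degrees at most $6$. The module $Y\o(Y/\E^+m)$ is a sum of copies of $Y$ shifted by at
most $2$, so it has generators and relations in degrees at most $8$. The map
\[
K\cdot(Y\o Y)_{\leq8}\,\big/\,K\cdot(Y\o\E^+m)_{\leq8}\longrightarrow Y\o(Y/\E^+m)
\]
is bijective in degrees at most $8$, and its source is generated in those degrees.
Hence it is an isomorphism, which proves \eqref{low}.

From \eqref{seven} we compute
\[
c_ie_i=t_im,\qquad q^-e_1=a_1a_2a_3\,m,\qquad q^+e_3=(a_1a_2a_3+c_2+t_2a_2)\,m.
\]
The last two are independent modulo $K^+\E^+m$, and have monodromy $s_2$. By symmetry
$q^-e_3$ and $q^+e_1$ are nonzero modulo $K^+\E^+m$, and they have monodromies $s_1$ and $s_3$. So
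there is a homogeneous $K$-basis of $\E^+m$ containing
\[
c_1e_1,\ c_3e_3\quad(\text{of degree }4),\qquad q^\pm e_1,\ q^\pm e_3\quad(\text{of degree }5).
\]
Any other nonzero product of a letter with $e_1$, $e_3$, or some $z_i$ has degree $3$, or has
degree $4$ and monodromy $\rho^{\pm1}$. It therefore does not involve these six basis elements.

The basis decomposes $Y\o\E^+m$ into copies of the $K$-module $Y\o K$. The components of
\eqref{X} at $c_3e_3$ and $q^\pm e_3$ are $z_2\o P^{c_3}$ and $z_2\o P^{q^\pm}$. By
\eqref{low}, Lemma \ref{pass} applies to them, with $j=4$ and $j=3$ respectively.

The monodromy of $P^{c_3}$ is $\rho s_3=s_2$. A word of $K_2$ followed by $c_1,c_3$, or $q^\pm$ has
monodromy outside $\{1,s_2\}$. So $P^{c_3}\in K_2$, and $\rho$-invariance gives the first claim of
\eqref{wb}. If a word of $P^{q^\pm}$ has two or more letters outside $T$, the first of
them is $c_2$. Since $P^{q^\pm}$ is $\rho$-invariant, there are no such words. A word with
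exactly one letter outside $T$ would have odd degree. So $P^{q^\pm}\in T$. As $P^{q^-}$ has
monodromy $\rho^2$, it vanishes.
\end{proof}

\subsection{Proof of Proposition \ref{two}}
For $f\in K^+$ put $\ell_1f=f^{t_2}$, $\ell_2f=f^{t_1}$, and $\ell_3=\ell_1+\ell_2$. Thus
$\ell_i$ removes a final $t_j$, with coefficient $1$ if $j\neq i$ and $0$ if $j=i$. Let $\mathcal S$ be
the space of $\rho$-invariant $P\in K$ of degree $2g+2$ and monodromy $\rho$ which satisfy
\eqref{wa} and \eqref{wb}. We will describe $\mathcal S$ completely.

For $P\in\mathcal S$ write $W_i=P^{c_i}$ and $R=P^{q^+}$. By \eqref{ad},
\begin{gather*}
G^{c_1}=\ad_1W_1+s_1\ell_1P,\qquad G^{c_2}=\ad_1W_2+s_1(R)t_1,\qquad G^{c_3}=\ad_1W_3,\\
G^{q^+}=\ad_1R+s_1W_2,\qquad G^{q^-}=s_1W_3.
\end{gather*}
Now take last letters in \eqref{wa}. The letter $c_1$ gives $G^{c_1}=s_2G^{c_3}$. So if
$W_2=R=0$, then all $\ell_iP$ vanish and $P=0$. Thus $P$ is determined by $W_2$ and $R$.

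The letter $c_2$ gives $G^{c_2}+s_2G^{c_2}\in K_2$, where the two terms lie in $K_1$ and
$K_3$. Hence $\ad_1W_2\in T$. Then every word of $[t_1,W_2]=\ad_1^2W_2$ contains exactly one
$c_1$. The centralizer of $t_1$ in the free algebra $K$ is $\k[t_1]$, so the same is true of
$W_2$. We claim that $W_2=\ad_1\beta_1$ for some $\beta_1\in T$. After subtracting
$\ad_1\bigl(s_1(W_2^{c_1})t_2\bigr)$, we may assume that no word of $W_2$ ends in $c_1$. No word of
$\ad_1W_2$ ends in $c_1$ either, so $W_2=W't_1$, and we conclude by induction on the degree.
The same induction shows that the kernel of $\ad_1$ on $T$ is $\k[t_1]$.

The letter $q^+$ gives $\ad_1R+s_1W_2=s_2s_1W_3=W_2$. Putting $\beta_{i+1}=\rho\beta_i$, we get
\begin{equation}\label{kap}
W_{i+1}=\ad_i\beta_i,\qquad R=\beta_i+s_i\beta_i+\kappa\,t_i^{g-1}\qquad\text{for some }\kappa\in\k.
\end{equation}

Conversely, let $\alpha_i\in T$ have weight $g$, with $\rho\alpha_i=\alpha_{i+1}$, and suppose that
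$u_i=\ad_i\alpha_i$ is $s_i$-invariant. Put $P[\alpha]=\sum_i\ad_{i-1}u_i$. If $\alpha_3$ is
symmetric, this is $P(\alpha_3)$ by \eqref{pa}. For $P[\alpha]$, formula \eqref{ad} gives
\begin{gather}
G+\bG=[t_2,u_2]+\ad_2\bigl([t_1,\alpha_1]+[t_3,\alpha_3]\bigr),\notag\\
W_i=\ad_{i-1}\,s_i\ell_i(\alpha_i+\alpha_{i+1}),\qquad R=\sum_i\ell_i\alpha_i,\qquad P[\alpha]^{q^-}=0.\label{data}
\end{gather}
So $P[\alpha]\in\mathcal S$. The choice $\alpha_i=t_i^{g-1}t_{i+1}$ gives the element
\[
P_0=\sum_i\bigl(\ad_{i-1}(t_i^{g-1})\,c_i+t_{i+1}^{g-1}q^+\bigr).
\]
For it, $\beta_i=t_i^{g-1}+t_{i+1}^{g-1}$ and $R=\sum t_i^{g-1}$, so $\kappa=1$.

Suppose now that $P\in\mathcal S$ has $\kappa=0$. Define $\alpha_i\in T$ by
$\ell_{i-1}\alpha_i=\beta_{i+1}$ and $\ell_{i+1}\alpha_i=s_i\beta_{i+1}$, so that $s_i\alpha_i=\alpha_i$.
Since $s_j\rho=s_{j+1}$, the element $s_j\beta_l$ depends only on $j+l$ modulo $3$. Hence
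$s_i\beta_{i+1}=s_{i-1}\beta_{i-1}=R+\beta_{i-1}$, and
\[
\ell_i\alpha_i=R+\beta_{i-1}+\beta_{i+1},\qquad
\ell_i(\alpha_i+\alpha_{i+1})=R+\beta_{i+1}=s_i\beta_{i-1}.
\]
By \eqref{kap} and \eqref{data}, $P[\alpha]$ has the same $W_i$ and $R$ as $P$. So $P=P[\alpha]$.

Every element of $\mathcal S$ therefore has the form $P(\alpha)+\kappa P_0$ with $\alpha$ symmetric. Under
$a_1=1$, $a_2=\varepsilon$ we have $t_1=t_3=c_1=1$, $t_2=c_2=0$, and $c_3=q^+=\varepsilon$. So
$\mu(P_0)=1$, whereas $\mu(P(\alpha))=0$. The hypothesis $\mu(P)=0$ forces $\kappa=0$, and the proposition
is proved. \qed

\section{Proof of the formula for $H^{4g-6}(\M_g)$}\label{ms}

\begin{thm}\label{mt}
For every $g\geq2$,
\[
H_c^{2g}(\M_g)\cong H_c^{2g}(\M_{g,1})\cong(\grt_1)_g.
\]
In particular, $H^{4g-6}(\M_g)$ is dual to $(\grt_1)_g$, and is pure of weight $6g-6$.
\end{thm}

\begin{cor}\label{nc}
The second cohomology of the necklace complex is
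\[
H^2(\G)\cong\Q^2\oplus\bigoplus_{g\geq3}(\grt_1)_g.
\]
The summand $(\grt_1)_g$ comes from graphs of genus $g$ with one boundary cycle, that is, from
first order deformations of the Lie bracket of $L$ itself.
\end{cor}

The summand $\Q^2$ is spanned by the two ribbon graphs having two vertices joined by three
edges. These are the graphs in the cubic term of the Moyal product of two necklaces \cite{GS}.

\begin{rem}
According to \cite{OA}, $\grt_1$ is free on one generator in each degree $3,5,7,\ldots$.
Granting this, the numbers $b_g=\dim H^{4g-6}(\M_g)$ are determined by
\[
\prod_{g\geq2}(1-x^g)^{-b_g}=\frac{1-x^2}{1-x^2-x^3}.
\]
For $g=2,\ldots,12$ they are $0,1,0,1,0,1,1,1,1,2,2$. For example, $H^{18}(\M_6)=0$.
\end{rem}

We will approximate an element of $Z_g$ by elements $P(\alpha)$, modulo higher and higher powers
of $2$. The approximations need not satisfy $\delta P(\alpha)=0$. What makes the argument work is that
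the error, even after division by a power of $2$, lies in the ideal $J$, which Proposition
\ref{two} allows.

\begin{lemma}\label{approx}
Let $P\in Z_g$ have integer coefficients. For every $k\geq0$ there is a symmetric $\alpha\in U_3$ such
that, modulo $2^k$, the element $\alpha$ is primitive, $P=P(\alpha)$, $\phi=\phi_P$, and $\Pi=0$.
\end{lemma}
\begin{proof}
For $k=0$ take $\alpha=0$. Given $\alpha$ for some $k$, write
\[
P=P(\alpha)+2^kP',\qquad\Pi=2^k\Pi',\qquad P'\in E_3,\quad\Pi'\in U_4.
\]
We check that $P'$ satisfies the hypotheses of Proposition \ref{two} modulo $2$. It is
$\rho$-invariant, with the right degree and monodromy. Modulo $t$, both $P$ and $P(\alpha)$ lie in $F$ and
are killed by the $D_i$ and $\mu$. Since $E_3/(t)=F\oplus Fa_3$ is torsion-free, the same holds for $P'$.

Consider the homomorphism $U_4\to U_3$ sending $t_{ij}$ and $t_{l4}$ to $t_{ij}$, where
$\{i,j,l\}=\{1,2,3\}$. Its kernel is generated by the differences $t_{ij}-t_{l4}$. It is invariant
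under the permutation $(14)(23)$, which sends $\Pi'$ to $-\Pi'$ by \eqref{har}. Since $U_3$ is
torsion-free, $\Pi'$ lies in the kernel, and so do its permutations. Now $2^k\delta P'=-\delta P(\alpha)$,
and $E_4$ is torsion-free. So $-\delta P'$ is given by \eqref{dp} with $\Pi'$ in place of $\Pi$, and its
reduction lies in $J$.

Proposition \ref{two} yields a symmetric $\alpha'$ with $P\equiv P(\alpha+2^k\alpha')$ modulo
$(2^{k+1},t)$. Apply Lemma \ref{lie} to the primitive element $P$ over $\Z/2^{k+1}$, and then apply
Lemma \ref{pent}. Any symmetric lift to $\Z$ of the resulting element has the required properties
for $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
Let $P\in Z_g$, scaled to have integer coefficients, and put $\psi_P=-\rho^2\phi_P$. In Lemma
\ref{approx} we have $\psi\equiv\psi_P$ modulo $2^k$. Since $k$ is arbitrary, $\psi_P$ is primitive,
satisfies \eqref{grt}, and determines $P$ by $P=B_{12}(\psi_P)$. It is a polynomial in $t_{12}$ and
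$t_{23}$, and a primitive polynomial over $\Q$ is a Lie polynomial. So $P\mapsto\psi_P$ is a linear
injection $Z_g\to(\grt_1)_g$. By \eqref{hz},
\[
\dim H_c^{2g}(\M_{g,1})\leq\dim(\grt_1)_g.
\]
The map $\M_{g,1}\to\M_g$ is smooth and projective, so $H_c^{2g}(\M_g)$ injects into
$H_c^{2g}(\M_{g,1})$. By \cite{CGP}, the weight zero subspace $W_0H_c^{2g}(\M_g)$ is the degree zero
cohomology of Kontsevich's graph complex in loop order $g$. By \cite{W}, this is isomorphic to
$(\grt_1)_g$. So the inclusions
\[
W_0H_c^{2g}(\M_g)\subset H_c^{2g}(\M_g)\subset H_c^{2g}(\M_{g,1})\subset(\grt_1)_g
\]
are equalities. The last assertion follows by Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nc}]
By \eqref{kon}, we must compute $H_c^{2g}(\M_{g,n})$, which is dual to $H^{4g-6+2n}(\M_{g,n})$, for
all $g\geq0$ and $n\geq1$. By \cite{H}, cohomology with any rational local coefficients vanishes above
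degree $4g-4+n$ on $\M_{g,n}$ for $g,n\geq1$, above $n-3$ on $\M_{0,n}$, and above $4g-5$ on $\M_g$.
So for $n\geq3$ only $(g,n)=(0,3)$ contributes, and it gives one dimension. For $n=1$ we get
$H_c^2(\M_{1,1})=\Q$ and the spaces of Theorem \ref{mt}, where $(\grt_1)_2=0$.

Finally let $n=2$, and let $\mathbb V$ be the local system formed by the first cohomology of the curves. For
$g\geq2$ the Leray spectral sequences give
\[
H^{4g-2}(\M_{g,2})\cong H^{4g-5}(\M_g;\mathbb V),\qquad
H^{4g-4}(\M_{g,1})\cong H^{4g-6}(\M_g)\oplus H^{4g-5}(\M_g;\mathbb V),
\]
and Theorem \ref{mt} shows that the last summand is zero. For $g=1$ the corresponding group is
$H^1(\M_{1,1};\mathbb V)$, which vanishes because the elliptic involution acts on $\mathbb V$ by $-1$.
\end{proof}

\end{document}
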